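\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}

\title{Hausdorff dimension of hitting distributions of degenerate diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the distribution of the point at which a diffusion in $\Rd$, with smooth and possibly degenerate coefficients, first meets an arbitrary closed set. Under H\"ormander's bracket condition, with drift allowed, we prove that this distribution has Hausdorff dimension at most $d-\beta_d$. The constant $\beta_d>0$ depends only on $d$, and not on the operator or on the number of brackets needed. This extends Bourgain's theorem on harmonic measure to all such operators. An example for a Kolmogorov operator shows that $\beta_d=O(1/d)$. Without the bracket condition the dimension may equal $d$, but for almost every starting point the distribution is still singular with respect to Lebesgue measure, even for stochastic equations with Lipschitz coefficients.
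\end{abstract}

\section{Introduction}

Brownian motion first meets a closed set on a small part of it, however large the set may be. \O ksendal proved that harmonic measure is singular with respect to Lebesgue measure \cite{O}. In the plane its dimension is at most $1$, by a theorem of Jones and Wolff \cite{JW}. In $\Rd$, Bourgain \cite{B} obtained the bound $d-b_d$ with $b_d>0$, and Wolff \cite{W} showed that $b_3<1$. Numerical values for $b_d$ can be found in \cite{BG2}.

Much less is known for degenerate operators. Hansen and Hueber \cite{HH} proved singularity for sub-Laplacians, and Badger and Genschaw \cite{BG1} established Bourgain's theorem for the heat equation. Here we answer the general question of whether a dimension drop holds for every diffusion satisfying the bracket condition.

Let $D\subset\Rd$ be open, $d\ge2$, and let
\begin{equation}\label{L}
L=\dv(a\nabla)+X_0,
\end{equation}
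where $a$ is a $C^\infty$ field of symmetric non-negative matrices and $X_0$ is a $C^\infty$ vector field. Write $X_1,\dots,X_d$ for the columns of $a$. Since $a^{1/2}$ is locally Lipschitz, $L$ generates a unique diffusion $\xi_t$, defined until it leaves $D$ (see \cite{SV}). Given a relatively closed set $K\subset D$ and a point $x\in D\setminus K$, set $T=\inf\{t\ge0:\xi_t\in K\}$. The hitting distribution of $K$ is
\[
\omega(E)=\omega^x_K(E)=\PP_x(T<\infty,\ \xi_T\in E).
\]

\begin{defi}
The bracket condition holds at $y\in D$ if $X_0,\dots,X_d$ and their iterated commutators span $\Rd$ at $y$. The open set of such points is denoted by $H$.
\end{defi}

This is the form given by Ole\u{\i}nik and Radkevi\v{c} \cite{OR} to H\"ormander's condition \cite{H}. Our main result reads as follows.

\begin{theorem}\label{teo1}
For each $d\ge2$ there is $\beta_d>0$ such that, for all $L$, $K$ and $x$ as above, the restriction of $\omega^x_K$ to $H$ is carried by a set of Hausdorff dimension at most $d-\beta_d$.

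If $L=\sum_{i=1}^mW_i^2+W_0$ for smooth vector fields $W_i$, then $H$ may be replaced by the set where the $W_i$ and their commutators span $\Rd$.
\end{theorem}

Dimension refers to the Euclidean metric. The theorem covers sub-Laplacians, their heat operators, and kinetic operators such as $\Delta_v+v\cdot\nabla_x$, and it makes no assumption on $K$. Operators with drift need not satisfy an elliptic Harnack inequality, and none is used.

One might expect the constant to deteriorate as the number of brackets grows. It does not, because the points at which long brackets are needed lie on countably many hypersurfaces. The dependence on $d$, however, cannot be removed.

\begin{theorem}\label{teo2}
Let $d=n+1\ge6$ and consider in $\Rd$ the Kolmogorov operator
\[
L=\tfrac12\,\partial_{x_1}^2+\partial_t+x_1\partial_{x_2}+\dots+x_{n-1}\partial_{x_n},
\]
which satisfies the bracket condition everywhere. There is a closed set $K\not\ni0$ such that $\omega^0_K\neq0$ and $\omega^0_K$ vanishes on all sets of dimension less than
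\[
d-\frac1{d-2}-2^{8-d}.
\]
\end{theorem}

Thus the best constant in Theorem \ref{teo1} is $O(1/d)$. We do not determine its order of magnitude, and we do not improve the known constants for the Laplacian.

When the bracket condition fails there may be no dimension drop, as an example in section 5 shows. Singularity survives. In the next statement $\omega^x_K$ is defined as before, for the solution of $d\xi=\sigma(\xi)\,dB+b(\xi)\,dt$.

\begin{theorem}\label{teo3}
Let $\sigma$ and $b$ be locally Lipschitz in $D$, and let $K\subset D$ be relatively closed. For Lebesgue almost every $x\in D\setminus K$, the measure $\omega^x_K$ vanishes on the set of density points of $K$. In particular it is singular with respect to Lebesgue measure.
\end{theorem}

This applies to every operator \eqref{L}. We do not know whether singularity holds for every starting point.

The proof of Theorem \ref{teo1} rests on an idea of Bourgain \cite{B}: if $\omega$ is too evenly spread in a cube, then $K$ is thick enough to shield the middle of the cube. We implement it by a second moment estimate in a negative Sobolev space, for which subellipticity suffices. The passage from one scale to many is by entropy averages, in the spirit of \cite{HS}.

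Section 2 contains the facts we need on subelliptic estimates and on the geometry of vector fields. Theorems \ref{teo1}, \ref{teo2} and \ref{teo3} are proved in sections 3, 4 and 5.

We write $|E|$ for Lebesgue measure and $\BB_s$ for the open Euclidean ball of center $0$ and radius $s$, with $\BB=\BB_1$. The letters $c$ and $C$ stand for positive constants that may change from line to line. A smooth function is flat at a point if it vanishes there together with all its derivatives. A vector field counts as a commutator of length one.

\section{Background facts}

\subsection{Subelliptic estimates.}
Let $\Td=\Rd/(2\pi\mathbb Z)^d$, and let $\|\cdot\|_s$ be the norm of the Sobolev space $H^s(\Td)$. Fix a large integer $M=M(d)$. Call an operator \eqref{L} on $\Td$ \emph{$A$-admissible} if its coefficients have $C^M$ norm at most $A$ and, at each point, some $d$ commutators of $X_0,\dots,X_d$ of length at most $2d$ have determinant at least $1/A$.

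By \cite[Chapter II, \S6]{OR} such an operator is hypoelliptic, and there is $\kappa=\kappa(d)\in(0,1)$ such that
\begin{equation}\label{sub}
\|u\|_{s+\kappa}\le C\,(\|Lu\|_s+\|u\|_s),\qquad u\in C^\infty(\Td),\quad 0\le s\le d+1.
\end{equation}
The proof involves only the lower bound for the determinant and finitely many derivatives of the coefficients. This determines our choice of $M$, and $C$ then depends only on $d$ and $A$. The same estimate holds for the adjoint $L^*=\dv(a\nabla)-X_0-\dv X_0$.

The transition semigroup $P_t$ has norm at most $e^{Ct}$ on each $L^p(\Td)$. Hence for $\lambda\ge\lambda_0(d,A)$ the resolvent $G_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$ is bounded on $L^2$. From this and \eqref{sub} we get
\begin{equation}\label{res}
\|G_\lambda f\|_{s+\kappa}+\|G_\lambda^*f\|_{s+\kappa}\le C(d,A,\lambda)\,\|f\|_s,\qquad -\kappa\le s\le d+1.
\end{equation}
Indeed, for $s\ge0$ one absorbs the last term in \eqref{sub} by interpolation with $L^2$. The case $s=-\kappa$ follows by duality, and the remaining ones by interpolation.

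\subsection{Balls and charts.}
Let $V_0,\dots,V_n$, $n\le d$, be smooth vector fields whose commutators of length at most $d$ span $\Rd$ at a point $y$. Give weight $2$ to $V_0$ and weight $1$ to the others, and add weights when taking brackets. Let $Z_j$ be the list of all commutators, with any bracketing, of weight $w_j\le2d$. The length of this list is bounded in terms of $d$.

Near $y$, let $\varrho(z,z')$ be the infimum of those $\rho$ for which $z$ and $z'$ are joined by a path $\gamma\colon[0,1]\to\Rd$ with
\[
\gamma'=\sum_j b_j(t)\,\rho^{w_j}Z_j(\gamma),\qquad \sum_jb_j(t)^2\le1 .
\]
This is a metric \cite{NSW}, whose balls we denote by $B(z,\rho)$. With constants depending on the fields,
\begin{equation}\label{euc}
c\,|z-z'|\le\varrho(z,z')\le C\,|z-z'|^{1/(2d)} .
\end{equation}

There are a neighborhood $U$ of $y$ and $\rho_0>0$ such that, for $z\in U$ and $\rho\le\rho_0$, there is a diffeomorphism $\Phi=\Phi_{z,\rho}$ of $\BB$ onto an open set with the following properties.
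\begin{enumerate}
\item[(i)] $B(z,c\rho)\subset\Phi(\BB)\subset B(z,\rho)$, and the quantities $|\det D\Phi|$, $|B(z,\rho)|$ and $|B(z,2\rho)|$ are comparable.
\item[(ii)] The pull-backs of the fields $\rho^{w_j}Z_j$ have norm at most $C$ in $C^{M+2}(\BB)$, and $d$ of them have determinant at least $c$ throughout $\BB$.
\end{enumerate}
These charts are due to Nagel, Stein and Wainger \cite{NSW}.

It is essential for us that \emph{the constants in} (i) \emph{and} (ii) \emph{depend only on $d$}, although $U$ and $\rho_0$ depend on the fields. This follows from Street's version of the theorem \cite[\S4]{S}. There the constants depend only on the dimension, the number of fields, their weights, and upper bounds for finitely many derivatives of the fields and of the coefficients expressing their brackets in terms of the fields themselves.

We apply that version to the $\rho^{w_j}Z_j$. If $w_i+w_j\le2d$, the bracket of $\rho^{w_i}Z_i$ and $\rho^{w_j}Z_j$ is again in the list. Otherwise it is a combination of members of the list with coefficients which, together with their derivatives, are $O(\rho)$. So for small $\rho$ all the relevant bounds depend only on $d$.

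\subsection{Dyadic cubes.}
Set $\tau=1/16$. By \cite{HK}, the metric space $(U,\varrho)$ has nested Borel partitions $\mathcal D_k$ such that each $Q\in\mathcal D_k$ has a center $c_Q$ with
\[
B(c_Q,\tau^k/3)\subset Q\subset B(c_Q,2\tau^k).
\]
We only use small cubes close to $y$, for which these balls lie in $U$. By (i), the volumes of such a cube and of its parent are comparable, with a constant depending only on $d$.

\section{Proof of Theorem \ref{teo1}}

\subsection{Removing countably many hypersurfaces.}
Consider all minors of all matrices whose columns are commutators of $X_0,\dots,X_d$. They form a countable family of smooth functions. Let $\Sigma$ be the set of points at which one of them vanishes without being flat.

If $f$ vanishes at $y$ and is not flat there, then some derivative $g=\partial^\alpha f$ satisfies $g(y)=0$ and $\nabla g(y)\ne0$. Hence $\Sigma$ is contained in a countable union of smooth hypersurfaces. Let $R_n$ be the set of points of $H\setminus\Sigma$ at which $a$ has rank $n$.

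\begin{lemma}\label{lemma1}
Each $y\in R_n$ has a neighborhood in which
\[
L=\sum_{k=1}^nV_k^2+V_0+\dv(r\nabla).
\]
Here $V_1,\dots,V_n$ are independent smooth fields, $r$ is a smooth non-negative matrix which is flat at all points of $R_n$ in that neighborhood, and the commutators of $V_0,\dots,V_n$ of length at most $d$ span $\Rd$ at $y$.
\end{lemma}

\begin{proof}
Let $\mathcal M_\ell$ be the module, over the formal power series at $y$, generated by the Taylor series of the commutators of $X_0,\dots,X_d$ of length at most $\ell$. Let $n_\ell$ be the dimension of the span of their values at $y$.

The minors of size $n_\ell+1$ formed from these commutators vanish at $y$, and so they are flat. By Cramer's rule, $\mathcal M_\ell$ is generated by any $n_\ell$ of the commutators that are independent at $y$. Thus $n_{\ell+1}=n_\ell$ implies $\mathcal M_{\ell+1}=\mathcal M_\ell$. In that case $\mathcal M_\ell$ contains all commutators, so that $n_\ell=d$. Likewise $n_1\ge1$. It follows that $n_d=d$.

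After permuting coordinates we may write, near $y$,
\[
a=\begin{pmatrix}a_1&a_2\\ a_2^t&a_3\end{pmatrix}
\]
with $a_1$ positive definite of size $n$. Let $V_1,\dots,V_n$ be the columns of $\binom{a_1}{a_2^t}a_1^{-1/2}$, and set
\[
r=\begin{pmatrix}0&0\\0&a_3-a_2^ta_1^{-1}a_2\end{pmatrix},\qquad V_0=X_0+\sum_{k=1}^n(\dv V_k)V_k .
\]
This gives the stated form of $L$. The entries of $r$ are minors of $a$ of size $n+1$ divided by $\det a_1$, so they are flat on $R_n$. Consequently $V_0,\dots,V_n$ generate $\mathcal M_1$. By the Leibniz rule, their commutators of length at most $d$ generate $\mathcal M_d$.
\end{proof}

The second assertion of Theorem \ref{teo1} now reduces to the first. Discard the points at which a minor of $(W_1,\dots,W_m)$ vanishes without being flat. At any other point, the formal module generated by $W_1,\dots,W_m$ has a basis whose values are independent. The columns of $a=\sum W_iW_i^t$ belong to this module and their values have the same span, so they generate it. Moreover $X_0=W_0-\sum(\dv W_i)W_i$. Hence the two bracket conditions agree at such points.

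\subsection{Evenly spread sets are hit at once.}

\begin{lemma}\label{lemma2}
Given $A\ge1$ and $\delta>0$, there is $\zeta=\zeta(d,A,\delta)>0$ with the following property. Let $L$ be $A$-admissible on $\Td$. Let $F$ be a closed set carrying a positive measure $\nu$ of mass at most $A$, and assume that
\[
\|\nu-J\|_{-\kappa/2}\le\zeta
\]
for some bounded function $J\ge1/A$. Then the hitting time $T_F$ of $F$ satisfies
\[
\PP_z(T_F>\delta)\le\delta,\qquad z\in\Td .
\]
\end{lemma}

\begin{proof}
Convolve $\nu$ and $J$ with a smooth probability density supported in $\BB_h$. Call the results $\nu_h$ and $J_h$, and set $f=\nu_h-J_h$. For large $\lambda$ write
\[
I(g)=\int_0^\infty e^{-\lambda t}g(\xi_t)\,dt .
\]
The Markov property gives $\EE_zI(f)^2=2G_{2\lambda}(f\,G_\lambda f)(z)$. By \eqref{res}, the function $G_{2\lambda}^*1$ is bounded in $C^1$, and hence is a multiplier of $H^{\kappa/2}$. Using \eqref{res} again,
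\begin{equation}\label{second}
\int\EE_zI(f)^2\,dz=2\int f\;G_\lambda f\;G_{2\lambda}^*1\,dz\le C(\lambda)\,\zeta^2 .
\end{equation}

If the path stays at distance greater than $h$ from $F$ up to time $\delta/2$, then
\[
\frac1{A\lambda}\le I(J_h)\le|I(f)|+\int_{\delta/2}^\infty e^{-\lambda t}\nu_h(\xi_t)\,dt .
\]
Take expectations, integrate in $z$, and use \eqref{second} and $\|P_t\nu_h\|_{L^1}\le Ae^{Ct}$. Since $F$ is closed, letting $h\to0$ shows that $q(z)=\PP_z(T_F>\delta/2)$ satisfies
\begin{equation}\label{mean}
\int q\,dz\le C(\lambda)\,\zeta+Ce^{-\lambda\delta/4}.
\end{equation}

To pass to every starting point, let $N$ be the least integer with $N\kappa>d/2$. Let $S$ be a sum of $N$ independent exponential times of rate $\lambda'$, independent of $\xi$. Fix $\lambda'\ge\lambda_0$ so large that $\PP(S>\delta/2)\le\delta/2$. For smooth $g$, \eqref{res} and Sobolev's embedding give
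\[
|\EE_zg(\xi_S)|=|(\lambda'G_{\lambda'})^Ng(z)|\le C(\lambda')\|g\|_{L^2}.
\]
So $\xi_S$ has a density of $L^2$ norm at most $C(\lambda')$. Therefore
\[
\PP_z(T_F>\delta)\le\frac\delta2+\EE_zq(\xi_S)\le\frac\delta2+C(\lambda')\Big(\int q\,dz\Big)^{1/2}.
\]
By \eqref{mean}, it suffices to choose first $\lambda$ large and then $\zeta$ small.
\end{proof}

\subsection{The estimate at one scale.}
Fix $y\in R_n$, and build the metric and the cubes of section 2 from the fields of Lemma \ref{lemma1}. Let $R$ be the part of $R_n$ in a small neighborhood of $y$. For $z\in Q\in\mathcal D_k$ set
\[
\Theta_k(z)=\frac{\omega(Q)}{|Q|}.
\]
In this subsection and the next, $c$ and $C$ depend only on $d$, while constants in the $O$ notation may depend on $L$.

\begin{lemma}\label{lemma3}
There is $\eta=\eta(d)>0$ such that, if $k$ is large enough and $Q\in\mathcal D_k$ meets $R$, then
\[
\omega\big(\{z\in Q:\Theta_{k+j}(z)>(1+\eta)^j\,\Theta_k(z)\ \text{for some } j\ge1\}\big)\ge\eta\,\omega(Q).
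\]
\end{lemma}

\begin{proof}
We may assume $\omega(Q)>0$. Then $Q$ meets $K$, so $x\notin Q$ for large $k$. Set $\rho=\tau^k/3$ and $\Phi=\Phi_{c_Q,\rho}$, so that $\Phi(\BB)\subset Q$.

\smallskip
\emph{The rescaled operator.} The pull-back of $\rho^2L$ is
\[
L_Q=\sum_{i=1}^nY_i^2+Y_0+E,
\]
where $Y_i$, $Y_0$ and $E$ are the pull-backs of $\rho V_i$, $\rho^2V_0$ and $\rho^2\dv(r\nabla)$. By (ii), the derivatives of $\Phi$ up to order $M+2$ are $O(\rho)$, and the coordinate fields pull back to fields of size $O(\rho^{-2d})$ in $C^{M+2}$. Since $Q$ meets $R$, each derivative of $r$ is $O(\rho^N)$ on $Q$ for every $N$. Thus the coefficients of $E$ tend to $0$ in $C^{M+1}$ as $k\to\infty$, uniformly in $Q$.

Choose $1$-forms $\alpha_i$ near $y$ with $\alpha_i(V_l)=\delta_{il}$ for $1\le i,l\le n$. The pull-back $\tilde\alpha_i$ of $\alpha_i/\rho$ takes the value $\delta_{il}$ on $Y_l$. On the other fields in (ii) its values are $O(\rho)$, together with their derivatives. So $\tilde\alpha_i$ has $C^{M}$ norm at most $C$.

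Since $Y_i=(\sum_lY_lY_l^t)\tilde\alpha_i$, each of $Y_0,\dots,Y_n$ is a combination of the columns and the drift of $L_Q$, with coefficients bounded in $C^{M}$, up to an error tending to $0$. By (ii) and the Leibniz rule, $L_Q$ satisfies on $\BB$ the bounds that define admissibility, with a constant depending only on $d$.

Fix a smooth function $0\le\chi\le1$ supported in $\BB_{7/8}$, with $\{\chi=1\}=\overline{\BB}_{3/4}$. On $\Td$ consider
\[
\tilde L=\chi L_Q+(1-\chi)\Delta .
\]
Close to $\overline\BB_{3/4}$ this is a $C^M$-small perturbation of $L_Q$, and away from that ball it is uniformly elliptic. Hence $\tilde L$ is $A$-admissible with $A=A(d)$. Inside $\BB_{3/4}$ its diffusion is $\Phi^{-1}(\xi)$, with a linear change of time.

\smallskip
\emph{The rescaled measure.} Suppose that the conclusion fails. Let $\nu$ be the restriction of $\omega/\omega(Q)$ to the part of $Q$ outside the set in the statement. Then $\nu$ is carried by $K$, its mass lies in $[1-\eta,1]$, and
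\begin{equation}\label{frost}
\nu(Q')\le(1+\eta)^j\,\frac{|Q'|}{|Q|},\qquad Q'\in\mathcal D_{k+j},\ Q'\subset Q .
\end{equation}
In particular, summing over these cubes for fixed $j$,
\[
\sum_{Q'}\Big|\nu(Q')-\frac{|Q'|}{|Q|}\Big|\le2\big((1+\eta)^j-1\big)+\eta .
\]

Let $\hat\nu$ and $J\,dz$ be the pull-backs to $\BB$ of $\nu$ and of Lebesgue measure divided by $|Q|$. By (i), $c\le J\le C$. By (ii) and the definition of $\varrho$, if $j\ge j_0(d)$ and $Q'\in\mathcal D_{k+j}$ meets $\Phi(\BB_{7/8})$, then $Q'\subset\Phi(\BB)$ and $\Phi^{-1}(Q')$ has diameter at most $C\tau^j$. Therefore, for $g$ supported in $\BB_{7/8}$ and $j\ge j_0$,
\begin{equation}\label{weak}
\Big|\int g\,d\hat\nu-\int gJ\,dz\Big|\le C\|g\|_{C^1}\big(\tau^j+(1+\eta)^j-1\big).
\end{equation}

Assume that $1+\eta\le\tau^{-\kappa/4}$. Then \eqref{frost} shows that $\chi\hat\nu$ gives mass at most $Cs^{d-\kappa/4}$ to each Euclidean ball of radius $s\le1$. Its Riesz energy of exponent $d-\kappa/2$ is thus bounded, and so
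\[
\|\chi(\hat\nu-J)\|_{-\kappa/4}\le C .
\]
By \eqref{weak}, each Fourier coefficient of $\chi(\hat\nu-J)$ tends to $0$ with $\eta$. Hence $\|\chi(\hat\nu-J)\|_{-\kappa/2}$ tends to $0$ with $\eta$, at a rate depending only on $d$. From \eqref{weak} we also get, for small $\eta$,
\begin{equation}\label{middle}
\omega(\Phi(\BB_{1/4}))\ge c\,\omega(Q).
\end{equation}

\smallskip
\emph{Shielding.} Let $\delta>0$. If $\eta$ is small in terms of $d$ and $\delta$, Lemma \ref{lemma2} applies to $\tilde L$, to the closed set
\[
F=\Phi^{-1}(K)\cup(\Td\setminus\BB_{3/4}),
\]
to the measure $\chi\hat\nu+(1-\chi)\,dz$ and to the function $\chi J+1-\chi$.

The probability that the diffusion of $\tilde L$ moves a distance $1/4$ by time $\delta$ is at most $C\delta$. So from any point of $\Phi(\partial\BB_{1/2})$, with probability at least $1-C\delta$, the process $\xi$ meets $K$ before leaving $\Phi(\BB_{3/4}\setminus\overline\BB_{1/4})$.

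Let $p$ be the probability that $\xi$, started at $x\notin Q$, reaches $\Phi(\partial\BB_{1/2})$ no later than $T$. The strong Markov property yields
\[
\omega(\Phi(\BB_{1/4}))\le C\delta\,p,\qquad\omega(Q)\ge(1-C\delta)\,p .
\]
This contradicts \eqref{middle} when $\delta=\delta(d)$ is small.
\end{proof}

\subsection{From one scale to the dimension.}

\begin{lemma}\label{lemma4}
There is $\varepsilon=\varepsilon(d)>0$ such that $\limsup_{k\to\infty}e^{-\varepsilon k}\Theta_k=\infty$ at $\omega$ almost all points of $R$.
\end{lemma}

\begin{proof}
Set $\theta=\log(1+\eta)$ and let $\varepsilon\le\theta/4$. If the conclusion fails, there is a Borel set $S\subset R$ with $\omega(S)>0$ on which $e^{-\varepsilon k}\Theta_k$ is uniformly bounded. By martingale convergence there is an arbitrarily small cube $Q_0\in\mathcal D_{k_0}$ with
\[
\omega(S\cap Q_0)\ge(1-\varepsilon)\,\omega(Q_0)>0 .
\]
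In this proof $\PP$ and $\EE$ refer to the normalized restriction of $\omega$ to $Q_0$. Put
\[
m_k=\frac{\Theta_{k_0+k}}{\Theta_{k_0}},\qquad\Delta_k=\log\frac{m_k}{m_{k-1}} .
\]
Everywhere $\Delta_k\le C$, and on $S$ we have $\log m_k\le\varepsilon k+C_S$. Thus, for large $N$,
\[
\sum_{k=1}^{2N}\EE\Delta_k=\EE\log m_{2N}\le C\varepsilon N .
\]

The number $\EE\Delta_k$ is an average of relative entropies, namely those of $\omega$ with respect to Lebesgue measure on the children of a cube. Pinsker's inequality gives
\[
\EE\Delta_k^-\le\EE(e^{-\Delta_k}-1)^+\le(\EE\Delta_k)^{1/2}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{var}
\EE\sum_{k=1}^{2N}\Delta_k^+\le C\sqrt\varepsilon\,N .
\end{equation}

Call an index $k<N$ \emph{steep} at $z$ if $m_{k+j}(z)>e^{\theta j}m_k(z)$ for some $j\ge1$. Applying Lemma \ref{lemma3} to the cubes that meet $S$ gives
\begin{equation}\label{steep}
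\PP(k\text{ is steep})\ge\eta(1-\varepsilon).
\end{equation}

Since $1/m_k$ is a supermartingale, $\inf_km_k\ge e^{-\varepsilon N}$ outside a set of probability at most $e^{-\varepsilon N}$. Take $z\in S$ outside that set. If $k<N$ and $k+j>2N$, then for large $N$
\[
\log\frac{m_{k+j}(z)}{m_k(z)}\le\varepsilon(k+j)+C_S+\varepsilon N\le3\varepsilon j+C_S<\theta j .
\]
So each index $k$ that is steep at $z$ has an associated $j$ with $k+j\le2N$.

Select the first steep index and its interval $[k,k+j)$, then the first steep index not yet covered, and so on. The intervals are disjoint and cover all steep indices. Hence there are at most $\theta^{-1}\sum_{k\le2N}\Delta_k^+(z)$ steep indices at $z$.

Averaging \eqref{steep} over $k<N$ and using \eqref{var}, we obtain
\[
\eta(1-\varepsilon)\le\varepsilon+e^{-\varepsilon N}+C\sqrt\varepsilon/\theta .
\]
This is false if $\varepsilon=\varepsilon(d)$ is small and $N$ is large.
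\end{proof}

We can now finish the proof of Theorem \ref{teo1}. Constants may again depend on $L$. Set
\[
\beta=\frac{\varepsilon}{2d\log(1/\tau)},
\]
and let $R'$ be the subset of $R$ on which the conclusion of Lemma \ref{lemma4} holds. For each large $k_1$, the set $R'$ is covered by disjoint cubes $Q\in\mathcal D_k$, with variable $k\ge k_1$, such that $e^{\varepsilon k}|Q|\le\omega(Q)$.

Given such a cube, put $s=\tau^{2dk}$, so that $s^{-\beta}=e^{\varepsilon k}$. By \eqref{euc} and (i), the Euclidean $s$-neighborhood of $Q$ has volume at most $C|Q|$. Hence $Q$ is covered by at most $C|Q|s^{-d}$ Euclidean balls of radius $s$. The sum of the $(d-\beta)$-th powers of all the radii is at most
\[
C\sum_Q e^{\varepsilon k}|Q|\le C\sum_Q\omega(Q)\le C .
\]
Letting $k_1\to\infty$ we get $\dim R'\le d-\beta$.

Countably many sets $R$ cover $H\setminus\Sigma$, and $\dim\Sigma\le d-1$. The theorem follows with $\beta_d=\min(\beta,1)$. \qed

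\section{Proof of Theorem \ref{teo2}}

The diffusion is $\xi_t=(t,x_1(t),\dots,x_n(t))$, where $x_1=B$ is a Brownian motion and $x_{j+1}'=x_j$. We build a set whose hitting time has its binary digits dictated by widely spaced digits of $x_n$.

Set $\Lambda=2^{n-1}$ and
\[
p_s(t,x)=\sum_{j=0}^{n-1}\frac{(s-t)^j}{j!}\,x_{n-j}.
\]
Then $p_s(\xi_s)=x_n(s)$ and $dp_s(\xi_t)=\frac{(s-t)^{n-1}}{(n-1)!}\,dB_t$. An integration by parts gives
\begin{equation}\label{pred}
\Lambda^k|p_s(\xi_t)-p_s(\xi_{t'})|\le\operatorname*{osc}_{[t',t]}B,\qquad s\le t'\le t\le s+2^{-k}.
\end{equation}

For $e\in\{0,1\}$ let
\[
I_e=\Big[\frac e2-\frac1\Lambda,\ \frac{e+1}2+\frac1\Lambda\Big]+\mathbb Z .
\]
To a sequence of digits $(e_k)_{k\ge0}$ associate the times $s_k=1+\sum_{j<k}e_j2^{-j-1}$. Let $K$ be the set of those $(t,x)$ for which some sequence of digits satisfies
\[
t=\lim_k s_k\qquad\text{and}\qquad\Lambda^kp_{s_k}(t,x)\in I_{e_k}\quad\text{for all }k\ge0 .
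\]
The space of sequences is compact, so $K$ is closed. It lies in $\{1\le t\le2\}$.

With positive probability the oscillation of $B$ on $[1,2]$ is at most $1/\Lambda$. On this event choose the digits successively so that
\[
\Lambda^kx_n(s_k)\in[e_k/2,(e_k+1)/2]+\mathbb Z .
\]
By \eqref{pred}, $\xi_t\in K$ for $t=\lim s_k$. Hence $\omega\ne0$.

We now estimate the measure of a Euclidean ball of center $(t^0,x^0)$ and small radius $\delta$. Let $N$ and $k_0$ be the least integers with $2^{-N}\le\delta^3$ and $\Lambda^{-k_0}\le\delta$. Outside an event of probability at most $C\delta^d$, we have $|B|\le1/\delta$ on $[0,2]$, and $B$ oscillates by at most $\delta$ on each subinterval of length $\delta^3$.

Suppose that this holds and that $\xi_T$ lies in the ball. Take digits witnessing that $\xi_T\in K$, and set $s=s_N$. Then
\[
|s-t^0|\le2\delta,\qquad|x(s)-x^0|\le C\delta,
\]
and, by \eqref{pred},
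\begin{equation}\label{digits}
\operatorname{dist}\big(\Lambda^kp_{s_k}(s,x(s)),\,I_{e_k}\big)\le1/\Lambda,\qquad k<N .
\end{equation}
There are at most $C\delta2^N$ words $e_0\dots e_{N-1}$ with $|s_N-t^0|\le2\delta$.

Fix one of these words, and fix $x_1(s),\dots,x_{n-1}(s)$. The $k$-th condition in \eqref{digits} confines $x_n(s)$ to intervals of length $\ell\Lambda^{-k}$, repeated with period $\Lambda^{-k}$, where $\ell=\frac12+\frac4\Lambda$. Each of them meets at most $\ell\Lambda+2$ intervals of the next generation. An interval of length $C\delta$ meets at most $C$ intervals of generation $k_0$. So $x_n(s)$ is confined to a set of length at most
\[
C(\ell\Lambda+2)^{N-k_0}\Lambda^{-N}\le C\delta\,2^{k_0-N}(1+12/\Lambda)^N .
\]

The Gaussian vector $x(s)$ has a density which is bounded uniformly for $1\le s\le2$. Summing over the words, we find that the ball has $\omega$ measure at most
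\[
C\delta^d+C\,\delta2^N\cdot\delta^{n-1}\cdot\delta\,2^{k_0-N}(1+12/\Lambda)^N
\le C\,\delta^{\,d-\frac1{n-1}-\frac{52}\Lambda}.
\]
Since $n-1=d-2$ and $52/\Lambda\le2^{8-d}$, the mass distribution principle completes the proof. \qed

\section{Proof and sharpness of Theorem \ref{teo3}}

The idea is to drive all starting points by the same noise. If a path first meets $K$ at a density point, then most neighboring paths have met $K$ already. By symmetry, this can be true for only half of the pairs of neighbors.

By localization we may assume that $D=\Rd$ and that $\sigma$ and $b$ are bounded and Lipschitz. We may also restrict attention to times in $[0,t_0]$ and to starting points in a bounded open set $W$. Constants may depend on all these data.

Let $\varphi_t(x)$ be a version of the solution which is continuous in $(t,x)$ (see \cite[\S4.5]{K}), and let $T(x)$ be its hitting time of $K$. By It\^o's formula, $e^{-C_qt}|\varphi_t(x)-\varphi_t(y)|^q$ is a supermartingale for each real $q$ and $x\ne y$. Thus
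\begin{align}
\PP\Big(\sup_t|\varphi_t(x)-\varphi_t(y)|>A|x-y|\Big)&\le C/A,\label{far}\\
\PP\Big(\inf_t|\varphi_t(x)-\varphi_t(y)|\le h\Big)&\le C\,(h/|x-y|)^{2d+2}.\label{near}
\end{align}

\begin{lemma}\label{lemma5}
There is a random function $N\in L^2(W)$ such that, almost surely,
\[
|\{y\in W:N(y)\le\lambda,\ \varphi_t(y)\in E\}|\le C\lambda\,|E|
\]
for all $t\le t_0$, all $\lambda>0$ and all Borel sets $E$.
\end{lemma}

\begin{proof}
Set
\[
N_h(x)=h^{-d}\,\big|\{y:\inf_t|\varphi_t(x)-\varphi_t(y)|\le h\}\big| .
\]
By \eqref{near} and Minkowski's inequality, $\EE N_h(x)^2\le C$. Hence suitable convex combinations of the $N_h$, with $h$ tending to $0$, converge almost surely in $L^2(W)$ to a function $N$.

Let $F\subset W$ be compact. Partition $F$ according to the cube of a grid of diameter $h$ that contains $\varphi_t(x)$. The squares of the measures of the pieces add up to at most $h^d\int_FN_h$. The Cauchy--Schwarz inequality then gives
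\[
|F|^2\le C\,|\{z:\operatorname{dist}(z,\varphi_t(F))\le h\}|\int_FN_h .
\]
In the limit, $|F|^2\le C|\varphi_t(F)|\int_FN$ for all $F$ and $t$. Apply this to compact subsets of the set in the statement.
\end{proof}

We claim that, almost surely, $|\{x\in W:T(x)=t\}|=0$ for every $t\in(0,t_0]$. Let $F$ be a compact subset of $\{T=t,\ N\le\lambda\}$. As $s\uparrow t$, the set $\varphi_s(F)$ avoids $K$ and lies in shrinking neighborhoods of the compact set $\varphi_t(F)\subset K$. So $|\varphi_s(F)|\to0$, and Lemma \ref{lemma5} gives $|F|=0$. This proves the claim.

Fix $\lambda$. Let $S$ be the random set of those $x\in W$ such that $N(x)\le\lambda$, $0<T(x)\le t_0$, and $\varphi_{T(x)}(x)$ is a density point of $K$. It is enough to show that $\EE|S|=0$. Consider
\[
\Pi_h=\{(x,y)\in S\times S:\ |x-y|<h,\ T(x)<T(y)\}.
\]
By the claim, the pairs with $T(x)=T(y)$ form a null set. Symmetry and Lebesgue's density theorem therefore give
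\begin{equation}\label{half}
\lim_{h\to0}h^{-d}\,\EE|\Pi_h|=\tfrac12\,|\BB|\;\EE|S| .
\end{equation}

By \eqref{far}, the pairs in $\Pi_h$ with $\sup_t|\varphi_t(x)-\varphi_t(y)|>Ah$ have expected measure at most $Ch^d/A$. For any other pair in $\Pi_h$,
\[
\varphi_{T(x)}(y)\in\big(\varphi_{T(x)}(x)+\overline\BB_{Ah}\big)\setminus K .
\]
For fixed $x\in S$ the set on the right has measure $o(h^d)$. By Lemma \ref{lemma5}, so does the set of such $y$.

Dominated convergence and \eqref{half} now give $\EE|S|\le C/A$. Since $A$ is arbitrary, Theorem \ref{teo3} is proved. \qed

\begin{example}
In Theorem \ref{teo3} all the measures $\omega^x_K$, for almost every $x$, are carried by one null set. That set cannot in general be chosen of dimension less than $d$.

Let $f=\sum_{k\ge2}k^{-2}f_k$, where the $f_k$ are independent fractional Brownian motions of index $1/k$. Almost surely $f$ is continuous, and the image of Lebesgue measure under $s\mapsto(f(s),s)$ has locally finite $\alpha$-energy for all $\alpha<2$. Fix such an $f$, and take
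\[
L=\partial_1^2,\qquad K=\{x:x_1\ge f(x_2)\}.
\]
The diffusion started at $x\notin K$ meets $K$ at the point $(f(x_2),x_2,\dots,x_d)$. If the starting point has a density, the hitting distribution therefore vanishes on every set of dimension less than $d$.
\end{example}

\end{document}
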